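\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,enumerate}

\def\R{\mathbb{R}}
\def\B{\mathbb{B}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cY{\mathcal{Y}}
\def\cA{\mathcal{A}}
\def\ve{\varepsilon}
\def\Si{\Sigma}
\def\G{\Gamma}
\def\g{\gamma}
\def\ov{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{assertion}[theorem]{Assertion}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\smallskip\noindent{\it Proof.}\hskip\labelsep}{\hfill$\Box$\par\medskip}

\begin{document}

\title{Complete embedded minimal surfaces of finite genus are proper}
\author{Claude}
\date{Autonomous unpublished manuscript}
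\maketitle

\begin{abstract}
We prove that every complete embedded minimal surface in $\R^3$ with finite genus and compact boundary is proper. This is the embedded Calabi-Yau conjecture for finite genus, previously known for surfaces with countably many ends. The main step is a scale-invariant local theorem for embedded minimal planar domains, in which the distance to the boundary is measured intrinsically. It follows that every end of a bounded complete embedded minimal surface has infinite genus, and that planes, helicoids, catenoids and Riemann minimal examples are the only complete embedded minimal surfaces of genus zero.

\vspace{.17cm}\noindent{\it Mathematics Subject Classification:} Primary 53A10, Secondary 49Q05, 53C42

\noindent{\it Key words and phrases:} Embedded Calabi-Yau problem, proper minimal surface, planar domain, limit end, injectivity radius, stable minimal surface.
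\end{abstract}

\section{Introduction.}

The Calabi-Yau problem asks how far a complete minimal surface in $\R^3$ can be from being proper. Immersed surfaces can be very far from it: Jorge and Xavier~\cite{jx} found complete nonflat examples in a slab, and Nadirashvili~\cite{na} found them in a ball. Embedded surfaces are much more rigid. Colding and Minicozzi~\cite{cm08} proved that completeness implies properness for embedded minimal surfaces of finite topology. Meeks and Rosenberg~\cite{mr06} extended this to surfaces of positive injectivity radius. The expected general result is the following one, which is Conjecture~1.1 of Meeks, P\'erez and Ros~\cite{mpr21}.

\begin{conjecture}[Embedded Calabi-Yau Conjecture for Finite Genus]\label{conj}
For connected embedded minimal surfaces in $\R^3$ with finite genus and compact boundary, completeness implies properness.
\end{conjecture}

Meeks, P\'erez and Ros proved the conjecture for leaves of minimal laminations of $\R^3$ in~\cite{mpr04}. In~\cite{mpr21}, which is the work closest to ours, they proved it for surfaces with countably many ends. The case of uncountably many ends remained open; see the survey by P\'erez~\cite{pe}. A surface with a Cantor set of ends has no annular ends and no simple limit ends, and these are the ends from which the analysis in~\cite{mpr21} starts. We prove the conjecture in full.

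\begin{theorem}\label{main}
Let $M\subset\R^3$ be a connected, complete, embedded minimal surface with finite genus and compact (possibly empty) boundary. Then $M$ is proper in $\R^3$.
\end{theorem}

\begin{corollary}\label{cor}
Let $M\subset\R^3$ be a connected, complete, embedded minimal surface with compact (possibly empty) boundary. Then:
\begin{enumerate}
\item Every end of $M$ of finite genus has a proper representative. In particular, if $M$ is bounded, then all of its ends have infinite genus.
\item If $M$ has finite genus, then it has at most two limit ends. If moreover $\partial M=\emptyset$ and $M$ lies in a halfspace, then $M$ is a plane.
\item If $M$ has genus zero and $\partial M=\emptyset$, then $M$ is a plane, a helicoid, a catenoid or a Riemann minimal example.
\end{enumerate}
\end{corollary}

\begin{remark}{\rm
By item~2, the countability hypothesis in item~3 of Theorem~1.3 of~\cite{mpr21} always holds. We do not address the existence of bounded complete embedded examples of infinite genus.}
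\end{remark}

Theorem~\ref{main} rests on a local theorem, whose statement needs a definition. By a {\em planar domain} we mean a compact, connected, embedded minimal surface $\Si\subset\R^3$ of genus zero. We denote by $I$ its injectivity radius function. We write $\B(p,R)$ for an open ball of $\R^3$ and set $\B(R)=\B(0,R)$. Let $\tau=10^{-3}$ and $\mu=10^8$. The large universal constant $\Lambda$ will be fixed after Lemma~\ref{annulus}.

\begin{definition}\label{config}{\rm
A {\em tripod of size $r$} in $\Si$ consists of three paths $\alpha_1,\alpha_2,\alpha_3$ of length at most $r$, going from a point $o$ to points $z_1,z_2,z_3$, such that for some $\ell>0$:
\begin{enumerate}[({A}1)]
\item $I\geq\ell$ along each $\alpha_i$, and $I(z_i)=\ell$.
\item $\alpha_j$ is disjoint from $\B(z_i,\Lambda\sqrt{\ell r})$ whenever $j\neq i$.
\end{enumerate}
Next let $(\varrho,\vartheta,x_3)$ be cylindrical coordinates, chosen after any rigid motion, and let $Q=\{\varrho\leq r,\ |x_3|\leq r\}$. A {\em crossing of size $r$} in $\Si$ consists of a {\em band} $\cB\subset\Si$ and a path $\beta\subset\Si\cap\B(\mu r)$, of any length, such that:
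\begin{enumerate}[(B1)]
\item $\cB$ is the possibly multivalued graph of a function $u$ on $\{r/2\leq\varrho\leq2r,\ |\vartheta|\leq2\pi\}$, with $|u|\leq\tau r$ and $|\nabla u|\leq\tau$.
\item $\beta$ joins a point of $\partial Q$ above $\cB$ to a point of $\partial Q$ below $\cB$. Here a point is {\em above} $\cB$ if it lies in the top face of $Q$, or has the form $(r,\vartheta,t)$ with $|\vartheta|\leq\pi$ and $t>u(r,\vartheta)$. {\em Below} is defined symmetrically.
\item $\cB$ and $\beta$ lie in different components of $\Si\cap\B(\Lambda r)$.
\end{enumerate}}
\end{definition}

\begin{theorem}\label{local}
There is a universal constant $C$ such that every tripod or crossing of size $r$ in a planar domain $\Si$ contains a point at intrinsic distance at most $Cr$ from $\partial\Si$.
\end{theorem}

The point is that $\partial\Si$ may be arbitrarily close to the configuration in $\R^3$. We prove Theorem~\ref{local} by induction on the size. If neither configuration occurs at sizes up to $1$, then every short loop is flanked by two large, nearly flat graphs with few small holes (Section~\ref{sec3}). In a limit these graphs become planes, which cut $\R^3$ into slabs where the surfaces are proper. Stable barriers can reach the boundary of such a slab only at isolated points, and these points are harmless (Section~\ref{sec4}). We can then use barriers to exclude both configurations at size $4$ (Section~\ref{sec5}). In Section~\ref{sec6} we deduce that a surface as in Theorem~\ref{main} has countably many ends, so that~\cite{mpr21} applies.

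Several ideas come from earlier work. The induction on scales, and the use of intrinsically distant points to produce stable surfaces, follow Colding and Minicozzi~\cite{cm08}. Planes through small necks, and the ordering of stable annuli to count the holes in such planes, appear in~\cite{cm15} for surfaces with boundary in a large sphere. Lemmas~\ref{ulsc} and~\ref{cores} are a form of the Local Picture Theorem on the Scale of Topology~\cite{mpr18}. The graph argument in Lemma~\ref{ulsc} and the separation argument in Assertion~\ref{oneend} adapt arguments of Meeks and Rosenberg~\cite{mr05}. Section~\ref{stable} is built on the Stability Lemma of~\cite{mpr16,cm15}.

\section{Preliminaries on limits of planar domains.}\label{sec2}

In a planar domain $\Si$, we denote the intrinsic distance by $d$, intrinsic balls by $B(y,R)$ and the second fundamental form by $A$. Every simple closed curve in the interior separates $\Si$ into two {\em sides}. Define
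\[
\rho(y)=\sup\{s\leq d(y,\partial\Si)\ :\ |A|\leq1/s\mbox{ on }B(y,s)\}.
\]
The functions $\rho$ and $I$ are $1$-Lipschitz, and $\rho\leq I$. The Gaussian curvature is nonpositive, so $I(y)$ is the smaller of $d(y,\partial\Si)$ and half the infimum of the lengths of noncontractible loops at $y$. When $I(y)<d(y,\partial\Si)$, it is realized by a simple geodesic loop.

{\bf Stable surfaces are always assumed to be two-sided, and linking numbers are taken mod~2.} For an immersed surface $X\colon G\to\R^3$, a path is {\em divergent} if it diverges in the interior of $G$. An {\em exit point} is the limit in $\R^3$ of a divergent path of finite length. We let $\delta(g)$ be the infimum of the lengths of divergent paths starting at $g$.

We will use the following known results.
\begin{enumerate}[(C1)]
\item (\cite{cm08}, Proposition~1.1.) There is $\delta_1>0$ such that if $s<I(y)$, then the component of $\Si\cap\B(y,\delta_1s)$ through $y$ is a disk contained in $B(y,s/2)$.

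\item (\cite{cm04}, Corollary~0.4.) There are $c>1$ and $\ve>0$ with the following property. Let $\Si_1,\Si_2\subset\B(cs)$ be disjoint embedded minimal surfaces with boundaries in $\partial\B(cs)$, both meeting $\B(\ve s)$, with $\Si_1$ a disk. Then $|A|\leq1/s$ on every component of $\Si_1\cap\B(s)$ that meets $\B(\ve s)$. When $\Si_2$ is flat, this is the {\em one-sided curvature estimate}.

\item A stable minimal surface satisfies $|A|\leq C/\delta$ for a universal $C$~\cite{sc}, and is a plane if it is complete~\cite{fs}. If a connected stable minimal surface in $\R^3-\{0\}$ has no exit point other than the origin, then its closure is a plane (the Stability Lemma, Lemma~3.3 in~\cite{mpr16}).

\item (\cite{mpr19}, Theorem~2.2, and \cite{cm15}, Theorem~0.9, together with the classification in~\cite{co,lr,mpr15}.) Let $M_n\ni0$ be planar domains with $\partial M_n\subset\partial\B(R_n)$, $R_n\to\infty$, $I(0)=1$, and $I\geq1/2$ at distance at least $1$ from the boundary. Then a subsequence does one of two things. It may converge smoothly with multiplicity one to a catenoid or a Riemann minimal example. Otherwise it converges to a foliation by parallel planes, away from two orthogonal lines along which the curvature blows up. In this second case, away from the lines $M_n$ consists of multivalued graphs that close up along circles enclosing both lines.

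\item (\cite{my,hs}.) Let $K$ be a smooth, compact, strictly convex body, and $O\subset K$ a compact embedded minimal surface with $\partial O\subset\partial K$. Let $F$ be either a component of $O$, or one side of a simple closed curve that does not bound in $O$. Let $W$ be the closure of a component of $K-O$ adjacent to $F$. Then $\partial F$ bounds an embedded stable minimal surface $\G\subset W$, homologous to $F$ in $W$ mod~2, with $\G\cap O\subset F$. The construction can be repeated for a subdomain disjoint from $F$, using $\G$ as a further barrier.

\item (\cite{cm08} and \cite{mpr21}, Theorems~1.3 and~3.3.) A connected, complete, embedded minimal surface with finite genus and compact boundary is proper if and only if it has countably many ends. In that case it has at most two limit ends.
\end{enumerate}

\subsection{Stable surfaces with small boundary.}\label{stable}

\begin{lemma}\label{blow}
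Let $G_k$ be stable minimal surfaces and $g_k\in G_k$ points with $\delta(g_k)=1$. Suppose that for each $R$, the exit points reached from $g_k$ by paths of length at most $R$ tend uniformly to the origin. Then a subsequence of $(G_k,g_k)$ converges smoothly, where $\delta$ remains positive, to a covering space of a plane punctured at the origin. On this limit, $\delta=|X|$.
\end{lemma}

\begin{proof}
By (C3) there is a stable limit $G$. It is incomplete, and its only exit point is the origin. The Stability Lemma shows that $G-X^{-1}(0)$ lies in a plane through the origin, so it covers the punctured plane. If $X^{-1}(0)$ were nonempty, the covering would be trivial and $G$ would be complete. The last statement is now clear.
\end{proof}

We call the exit along a divergent path $\alpha$ of finite length {\em isolated} if all sufficiently short divergent paths starting on a final segment of $\alpha$ have the same limit as $\alpha$.

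\begin{lemma}\label{noexit}
A stable minimal surface $G$ in $\{x_3>0\}$ has no isolated exit in $\{x_3=0\}$.
\end{lemma}

\begin{proof}
Suppose there is one, at the origin. Take a shortest divergent geodesic from a point of $\alpha$ close to its end, and parameterize it as $g(t)$, where $t$ is the remaining length. It ends at the origin, $\delta(g(t))=t$, and $0<x_3(g(t))\leq t$. Lemma~\ref{blow} applies to the surfaces $\frac1tG$ as $t\to0$. The functions $x_3/x_3(g(t))$ subconverge to a positive harmonic function on a covering of a punctured plane, and such a function is constant. Thus $t\,|\nabla\log x_3|(g(t))\to0$. Integrating gives $x_3(g(t))\geq c\sqrt t$ for some $c>0$ and all small $t$, a contradiction.
\end{proof}

\begin{lemma}\label{annulus}
There is $\Lambda_0>1$ with the following property. Let $\G$ be a compact, connected, embedded stable minimal surface with a boundary component $\g\subset\ov\B(z,2\ell)$. Let $R\geq\Lambda_0\ell$, and suppose that $\partial\G-\g$ is nonempty and at intrinsic distance at least $\Lambda_0R$ from $\g$. Then $\G$ contains an annulus, at intrinsic distance at most $2\Lambda_0\ell$ from $\g$, that meets each sphere $\partial\B(z,t)$, $\Lambda_0\ell\leq t\leq R$, almost orthogonally in a closed curve. After scaling, this curve is $\tau$-close in $C^1$ to a great circle.
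\end{lemma}

\begin{proof}
Consider the points $y$ with $\Lambda_0\ell/2\leq d(y,\g)\leq2R$. If $\Lambda_0$ is large, Lemma~\ref{blow} shows that $|y-z|/d(y,\g)$ is as close to $1$ as we wish. It also shows that, on the scale $d(y,\g)$, the surface is close to a covering of a plane punctured at $z$. Take a component of the set of such points with $\Lambda_0\ell\leq|y-z|\leq R$. It is compact and $|X-z|$ has no critical points on it, so it is an annulus fibered by closed level curves. Each arc of length $3\pi t$ in the level curve of radius $t$ is close to a great circle. The curve is embedded, so all these great circles are close to one another. Hence the curve covers one of them under projection, and the degree is one by embeddedness.
\end{proof}

{\bf We now fix $\Lambda\geq100\max\{\mu,\Lambda_0\}$.} Using (C3), we take it so large that the following holds.
\begin{enumerate}[(D)]
\item If $\G$ is stable, $y\in\G\cap\B(\mu)$ and $\delta(y)\geq\Lambda/4$, then the component of $\G\cap\B(2\mu)$ through $y$ is the intersection of $\B(2\mu)$ with a graph of gradient at most $\tau$ over the disk of radius $4\mu$ about $y$ in $T_y\G$.
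\end{enumerate}

\subsection{Intrinsic limits.}

To keep track of all parts of a sequence of surfaces at once, we use ultralimits. Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Limits in $n$ are taken along $\omega$, and {\em almost all $n$} means all $n$ in a set belonging to $\omega$.

Consider pairs $(\Si_n,\Si_n^\circ)$, where $\Si_n$ is a planar domain and $\Si_n^\circ$ is an open subset of its interior. The {\em depth} of a point is its intrinsic distance to $\Si_n-\Si_n^\circ$. A sequence of points or sets is {\em deep} if its minimal depth tends to infinity. The {\em limit} $\cM$ is the set of deep sequences $y=(y_n)$ with $\lim|y_n|<\infty$. It carries the distance $d(y,y')=\lim d(y_n,y_n')\in[0,\infty]$, and points at distance zero are identified. A {\em galaxy} is a maximal set of points at finite distance from each other; it is a complete geodesic space. The {\em position} of $y$ is $X(y)=\lim y_n\in\R^3$. The functions $I$ and $\rho$ pass to the limit. We use the following terms.
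\begin{itemize}
\item A {\em neck point} is a point where $I=0$. A {\em piece} is a component of $\{I>0\}$.
\item A {\em regular point} is a point where $\rho>0$. A {\em leaf} is a component of $\{\rho>0\}$.
\end{itemize}
Each leaf is an oriented minimal surface, immersed by $X$. Its compact subdomains are smooth limits of subdomains of $\Si_n$, which we call their {\em lifts}. Leaves do not cross, because $\Si_n$ is embedded. Distinct regular points with the same position have neighborhoods with disjoint lifts. They are therefore ordered in the normal direction, and this order is preserved when they are continued along a common path.

\begin{lemma}\label{contact}
Let $y\neq y'$ have the same position, with $I(y),I(y')>0$. Then both points are regular, and they have neighborhoods with the same image.

Suppose in addition that they lie in different pieces $Y,Y'$. Let $G$ be the component through $(y,y')$ of $\{(v,v')\in Y\times Y':X(v)=X(v')\}$, which we call a {\em contact surface}. Then $G$ is a stable minimal surface, and the normalized distance between its two lifts converges to a positive Jacobi function $w$ on $G$. Every divergent path of finite length in $G$ converges to a pair of points, at least one of which is a neck point.
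\end{lemma}

\begin{proof}
Small intrinsic balls about $y_n$ and $y_n'$ are disjoint disks, so (C1) and (C2) bound their curvatures. The maximum principle gives the first statement. The Harnack inequality produces $w$, which implies stability. Finally, suppose that $I>0$ at both limit points of a path of finite length. Then these points lie in $Y$ and $Y'$, and by the first statement the pair belongs to $G$.
\end{proof}

\begin{lemma}\label{pigeon}
Let $K\subset\R^3$ be compact and let $y_n\in\Si_n\cap K$ be deep. Suppose that the diameter, with respect to $d$, of the component of $\Si_n\cap K$ through $y_n$ tends to infinity. Then two points of $\cM$ at infinite distance have the same position in $K$.
\end{lemma}

\begin{proof}
If $L_n\to\infty$ slowly, then the component contains deep points at distances $L_n,2L_n,\ldots,\lfloor L_n\rfloor L_n$ from $y_n$. Two of them are at Euclidean distance tending to zero.
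\end{proof}

\begin{lemma}\label{ulsc}
Suppose that $I\geq1/2$ on $\cM$, and let $c=(c_n)\in\cM$ satisfy $I(c)<\infty$. Then, for every $R$, the component of $\Si_n\cap\ov\B(c_n,R)$ through $c_n$ has bounded diameter.
\end{lemma}

\begin{proof}
The galaxy $Y$ of $c$ is not a plane, since $I(c)<\infty$. Call a compact set $K$ {\em bad} if some component of $\Si_n\cap K$ through a point of $Y$ has unbounded diameter. There are no neck points, so all contact surfaces are complete and hence are planes. By Lemma~\ref{pigeon}, a bad set meets a plane that is the image of a leaf. By Lemma~\ref{contact}, this plane is disjoint from $X(Y)$.

Suppose there is a bad set. All such planes are parallel, so we may assume that they are horizontal and that $\inf_Yx_3=0$. Let $h=\sup_Yx_3$. The one-sided curvature estimate and the maximum principle show that $x_3>0$ on $Y$. They also give $\eta\in(0,h)$ such that all points of $Y$ of height at most $\eta$ are regular, with nearly vertical normal. No compact subset of $\{0<x_3<h\}$ is bad.

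Let $\Omega$ be a component of $Y\cap\{x_3<\eta\}$. Any compact path in $\Omega$ lifts to a component of $\Si_n\cap K$, where $K\subset\{0<x_3<\eta\}$ is a suitable convex body. This component has its boundary in $\partial K$, so it separates $K$. The third coordinate of its normal has constant sign, so it meets each vertical line at most once. Therefore $\Omega$ is a graph with bounded gradient, and $x_3=\eta$ on its boundary, if any. A logarithmic cutoff shows that the bounded harmonic function $\eta-x_3$ is constant on $\Omega$. Thus $Y$ is a plane, a contradiction.
\end{proof}

\subsection{The surface near a short loop.}

\begin{definition}{\rm
A {\em ring of radius $t$ about $c\in\R^3$} is a closed curve $\sigma\subset\Si$ along which $\rho\geq t/100$, and such that $(\sigma-c)/t$ is $\tau$-close in $C^1$ to a unit circle centered at the origin. A {\em double ring of width $\theta$} is a pair of disjoint such rings $\sigma^\pm$, where $\sigma^-$ is obtained by moving $\sigma^+$ along the normal lines of $\Si$ by at most $\theta t$. The union of the open normal segments between them is the {\em gap}.

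A {\em $\theta$-core} is a double ring of width $\theta$, together with a simple closed curve $\g\subset\Si\cap\B(c,\theta t)$ of length at most $\theta t$ that separates $\sigma^+$ from $\sigma^-$. Its {\em body} is the component of $\Si\cap\B(c,\Lambda t)$ that contains $\sigma^+$. We require the body to miss the gap, to contain $\g$, and to contain a path in $\B(c,2t)$ from $\sigma^+$ to $\sigma^-$.}
\end{definition}

For small $\theta$, the convex hull property shows that $\g$ is noncontractible. Hence $I\leq\theta t$ along $\g$.

\begin{lemma}\label{cores}
For every $\theta>0$ there is $L(\theta)$ such that, if $d(x,\partial\Si)>L(\theta)I(x)$, then $\Si$ has a $\theta$-core whose body lies in $B(x,L(\theta)I(x))$.
\end{lemma}

\begin{proof}
Given $R$, assume that $d(x,\partial\Si)>4RI(x)$. Starting at $x$, repeatedly replace the current point $y$ by a point of $B(y,RI(y))$ where $I<I(y)/2$, as long as there is one. The process stops at a point $c\in B(x,2RI(x))$ with $I(c)\leq I(x)$ and $I\geq I(c)/2$ on $B(c,RI(c))$. It suffices to show that for large $R$ this last ball contains the body of a $\theta$-core.

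If not, there are counterexamples with $c_n=0$, $I(c_n)=1$ and $R_n\to\infty$. Apply Lemma~\ref{ulsc} with $\Si_n^\circ=B(c_n,R_n)$. Along a subsequence, there are $R_n'\to\infty$ such that the component $M_n$ of $\Si_n\cap\ov\B(R_n')$ through $c_n$ lies in $B(c_n,R_n/2)$. Now (C4) applies.

Fix $t_*$ large and then $t$ much larger. In each case of (C4), for large $n$ the surface $M_n$ contains two consecutive, nearly flat annular graphs over $\{t_*/2\leq\varrho\leq2t\}$, at heights much smaller than $t$. Their inner boundaries are joined by a path in $M_n\cap\{\varrho\leq t_*/2\}\cap\B(t)$. For a catenoid or a Riemann example, these graphs come from two consecutive ends. In the remaining case, take two consecutive graphs near height zero and follow them inward to a point of one of the singular lines. By (C2), they belong to the same component in a small ball about that point.

Let $\g$ be the curve over $\{\varrho=t_*\}$ on one of the graphs, and let $\sigma^+$ be the curve over $\{\varrho=t\}$ on the same graph. Let $\sigma^-$ be the normal displacement of $\sigma^+$ to the other graph. Then $\sigma^+$ lies on the outer side of $\g$ and $\sigma^-$ on its inner side. This is a $\theta$-core with body in $M_n$, a contradiction.
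\end{proof}

\section{Short loops are flanked by planes.}\label{sec3}

A pair $(\Si,\Si^\circ)$ is {\em good} if $\Si^\circ$ contains no tripod and no crossing of $\Si$ of size at most $1$. This property is preserved by rigid motions and by expanding homotheties. {\bf In this section and the next, $\cM$ is the limit of a sequence of good pairs.}

\begin{lemma}\label{two}
Let $y\in\cM$ be regular. The neck points that are limits of regular paths of length less than $1$ starting at $y$ have at most two distinct positions. If $\Si_n^\circ$ contains no tripod of size $r$, the same holds for paths of length less than $r$.
\end{lemma}

\begin{proof}
Suppose that paths $\alpha_1,\alpha_2,\alpha_3$ lead to neck points with distinct positions $p_1,p_2,p_3$. The preimage of a point in a leaf is discrete. So, after perturbing the paths and their common starting point, we may assume that $X(\alpha_j)$ stays at distance at least $3\ve>0$ from $p_i$ for $i\neq j$. Choose $\ell$ with $\Lambda\sqrt{\ell r}<\ve$ and with $I>2\ell$ on the part of each $\alpha_i$ outside $\B(p_i,\ve)$. Lift each $\alpha_i$ to $\Si_n$, and stop it at the first point where $I=\ell$. The result is a tripod of size $r$.
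\end{proof}

\begin{definition}{\rm
A {\em sheet} is a leaf that $X$ maps diffeomorphically onto $\Pi-Z$, where $\Pi$ is a plane and $Z$ has at most four points in any open disk of radius $1/10$. The points of $Z$ are its {\em punctures}.}
\end{definition}

\begin{lemma}\label{plug}
Let $S$ be a sheet with plane $\Pi$, let $q\in\Pi$ and $\ve>0$. Let $\Theta_n$ be curves whose intersection with $\B(q,\ve)$ lies in $\Si_n^\circ$ and avoids the component of $\Si_n\cap\B(q,\ve)$ containing the lifts of $S$ near $q$. Let $Q$ be a small enough cylinder as in Definition~\ref{config}, centered at $q$ with axis normal to $\Pi$. Let $\sigma_n\subset\partial Q$ be the lift of $S\cap\partial Q$. Then, for almost all $n$, no arc of $\Theta_n\cap Q$ joins the two components of $\partial Q-\sigma_n$. In particular, if $\Theta_n$ is closed, then its linking number with $\sigma_n$ is zero.
\end{lemma}

\begin{proof}
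Such an arc would form a crossing with the lift of an annulus of $S$ about $\sigma_n$.
\end{proof}

The next proposition is the main result of this section.

\begin{proposition}\label{sheets}
Let $x=(x_n)$ be a neck point of $\cM$, and let $\ve_n\to0$ satisfy $\ve_n/I(x_n)\to\infty$. For almost all $n$ there is a core with center $c_n$, curve $\g_n$ and body in $B(x_n,\ve_n)$, with the following property. Each side $\Si_n^\pm$ of $\g_n$ contains rings $\sigma_0^\pm,\ldots,\sigma_{k_n}^\pm$ about $c_n$, the first being that of the core. Their radii satisfy $2t_k\leq t_{k+1}\leq3t_k$ and $\frac1{100}<t_{k_n}\leq\frac3{100}$. Furthermore:
\begin{enumerate}
\item $\sigma_k^\pm$ and $\sigma_{k+1}^\pm$ are joined in $\Si_n^\pm$ by a path of length at most $10t_k$.
\item Choose any $k=k(n)<k_n$ and take the limit of $(\Si_n-c_n)/t_k$. Then $\g_n$ collapses to the origin, and $\sigma_k^\pm,\sigma_{k+1}^\pm$ converge to curves in one sheet, whose lifts lie in $\Si_n^\pm$.
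\item The rings $\sigma_{k_n}^\pm$ converge to curves in sheets $S^\pm\subset\cM$, and $x$ lies in the closure of both $S^+$ and $S^-$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\theta_n\to0$ so slowly that $L(\theta_n)I(x_n)\leq\ve_n$, and take a $\theta_n$-core from Lemma~\ref{cores}. Let $D_n$ be half the depth of $x_n$. Call a double ring of radius $t$ {\em clean} if its gap contains no point of $\Si_n$ with $\rho\geq t/1000$ and depth at least $D_n+100t$.

The double ring of the core is clean for almost all $n$. Indeed, a point $y$ violating this lies outside the body. Since $\theta_n\to0$, the graphical disk about $y$ is squeezed between those about the two rings. It contains a band of size $10^{-7}t_0$ centered at $y$. The body contains a path in $\B(y,4t_0)$ from one side of this band to the other, and so we would have a crossing.

\begin{assertion}\label{step}
Suppose that for almost all $n$ we have a clean double ring $\sigma^\pm\subset\Si_n^\pm\cap B(x_n,1)$ about $c_n$, with width $\theta_n$ and radius $t\in[t_0,1/100]$. Then, in the limit of $(\Si_n-c_n)/t$, the rings $\sigma^\pm$ converge to curves in sheets. Moreover, for almost all $n$ there is a clean double ring about $c_n$ with width $\theta_n$ and radius in $[2t,3t]$. Its components are joined to $\sigma^\pm$ by paths in $\Si_n^\pm$ of length at most $10t$, along which $\rho\geq t/1000$.
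\end{assertion}

\begin{proof}
We work in the rescaled limit, where there are no tripods or crossings of size at most $1/t\geq100$. The curve $\g_n$ collapses to the origin and $I\to0$ along it. Hence the limits of $\sigma^\pm$ lie in different pieces $Y^\pm$, whose regular parts lift to $\Si_n^\pm$. The two limit rings have the same image. They define a closed curve $\sigma$ in a contact surface $G\subset Y^+\times Y^-$. Lemmas~\ref{contact} and~\ref{two} give:
\begin{enumerate}[(E1)]
\item From any point of $G$, at most four exit points are reached by paths of length less than $1/t$.
\end{enumerate}

An {\em intruder} over $(y^+,y^-)\in G$ is a regular point with the same position that lies strictly between $y^+$ and $y^-$. An intruder can be continued over a path in $G$ until it converges to a point that is not regular. By Lemma~\ref{contact}, that point is a neck point. By Lemma~\ref{two}, for paths of length less than $100$ this can happen at no more than two positions. So an intruder can be continued over a small perturbation of any path in $G$. Once it is near $\sigma$, we can move it, by a path of length at most $10$, over a point of $\sigma$ at distance at least $1/100$ from its two exceptional positions. There it satisfies $\rho\geq1/200$, and its lift meets the gap. Since the double ring is clean, we conclude:
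\begin{enumerate}[(E2)]
\item No intruder lies in $Y^+\cup Y^-$. No intruder whose depth before rescaling is at least $D_n+200t$ lies over a point of $G$ within distance $20$ of $\sigma$.
\end{enumerate}

{\bf We next show that exits of $G$ away from the origin are removable.} Let $\alpha$ be a divergent path of finite length with limit $q\neq0$. By (E1), this exit is isolated. Take $g\in\alpha$ close to the end, and let $s=|X(g)-q|$. By Lemma~\ref{blow}, $G$ contains a nearly flat multivalued graph through $g$, defined over $\{s/2\leq\varrho\leq2s,\ |\vartheta|\leq4\pi\}$ in a plane through $q$. Its two lifts are graphs of functions $u^\pm$, say with $u^+>u^-$. For small $s$, the ball $\B(q,\Lambda s)$ misses $\g_n$. The two lifts then lie in different components of the intersection of the surface with this ball.

If $u^+(s,2\pi)<u^-(s,0)$, then the graph of $u^-$ and the curve given by $u^+(s,\vartheta)$, $0\leq\vartheta\leq2\pi$, form a crossing. Hence $u^+(s,2\pi)>u^-(s,0)$, and in the same way $u^+(s,0)>u^-(s,2\pi)$. So the intervals $[u^-,u^+]$ at $(s,0)$ and at $(s,2\pi)$ overlap. By (E2), no endpoint of one is interior to the other. They must coincide, which means that the graph closes up to an annulus in $G$.

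As $g$ runs along $\alpha$, these annuli sweep out an end of $G$. On this end $|\nabla|X-q||\to1$, and the level curve of radius $s$ has length $(2\pi+o(1))s$. Hence the end is conformally a punctured disk, and $X$ extends across the puncture without branching.

Fill in all such punctures. The resulting surface is stable, by a logarithmic cutoff about the added points, and it has no exit point other than the origin. By the Stability Lemma it lies in a plane $\Pi$, and over $\Pi-\{0\}$ it is a covering space. If $0\in\Pi$, the covering is trivial because $\sigma$ winds once around the origin. If $0\notin\Pi$, it is trivial because $\Pi$ is simply connected. Thus $X$ maps $G$ diffeomorphically onto $\Pi-Z$, and by (E1) the set $Z$ has at most four points in any disk of radius $1/(10t)\geq10$. The leaves containing the two projections of $G$ are obtained from $G$ by adding some points of $Z$, so they are sheets.

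{\bf Finally we construct the new double ring.} The function $w$ of Lemma~\ref{contact} is positive and harmonic on $\Pi-Z$. It extends superharmonically to $\Pi$, and so it is constant. The plane $\Pi$ passes within $\tau$ of the origin. Choose a circle in $\Pi$, centered at the projection of the origin, with radius in $[2,3]$ and at distance at least $1/10$ from $Z$. Join it to $\sigma$ by a segment at distance at least $1/100$ from $Z$. The lifts of the circle give a double ring. Since $w$ is constant and the radius has at least doubled, its width is at most $\theta_n$. It is clean by the second part of (E2). The lifts of the segment are the required paths.
\end{proof}

For each $n$, add double rings as in Assertion~\ref{step} for as long as this is possible and the radius is at most $1/100$. All these rings lie in $B(x_n,\ve_n+30t_k)\subset B(x_n,1)$. If the process stopped at a radius at most $1/100$ for almost all $n$, the assertion would provide one more ring. So it passes that radius, and item~1 holds. Item~2 follows by applying the assertion to the chosen indices, since the connecting paths have regular limits. In particular, for each fixed $j$ the rings $\sigma_{k_n-j}^\pm$ converge to curves in the same sheet $S^\pm\subset\cM$. These curves are within distance $2^{-j}$ of $x$, which proves item~3.
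\end{proof}

\begin{corollary}\label{approx}
Suppose that $y^k\in\cM$, $I(y^k)\to0$ and $X(y^k)\to p$. Then there are a plane $\Pi\ni p$, a closed discrete set $Z\subset\Pi$ and, along a subsequence, connected graphs $T^k\subset\cM$ of regular points that converge smoothly to $\Pi-Z$ and satisfy $d(y^k,T^k)\to0$.
\end{corollary}

\begin{proof}
Index the pointed surfaces $(\Si_n,y_n^k)$ by $(k,n)$, and use the product ultrafilter for which the limit in $n$ is taken first. The points $y_n^k$ define a neck point of this limit, so Proposition~\ref{sheets} gives a sheet. Each compact subdomain of this sheet lifts to a graph in $\Si_n$, for almost all $k$ and then almost all $n$. The limits in $n$ of these graphs are the $T^k$.
\end{proof}

\section{The slabs between the planes.}\label{sec4}

Let $\cP\subset\R^3$ be the union of the planes of all sheets of $\cM$.

\begin{lemma}\label{thin}
The set $\cP$ is a closed union of parallel planes, and it contains the position of every neck point. If a piece has a point over a plane $\Pi\subset\cP$, then it is a flat leaf whose image lies in $\Pi$.
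\end{lemma}

\begin{proof}
The planes are parallel because leaves do not cross. Proposition~\ref{sheets} gives the statement on neck points. Suppose that the planes of a sequence of sheets converge. Their sets of punctures subconverge to a set with the same bound on the number of points, and a diagonal sequence of lifts converges to part of a sheet in the limit plane. So $\cP$ is closed.

Now suppose that $I(y)>0$ and that $X(y)$ lies in the plane $\Pi$ of a sheet $S$. Let $N_n\ni y_n$ be a disk of fixed size given by (C1). Choose a circle in $\Pi$ about $X(y)$, of much smaller radius $s$, that avoids the punctures. Its lift $\sigma_n$ bounds a minimal graph $\Delta_n$, and these graphs converge to a flat disk. By the maximum principle, any subdisk of $N_n$ with boundary in $\Delta_n$ is contained in $\Delta_n$.

If $\sigma_n$ meets $N_n$, then it lies in $N_n$, and so $\Delta_n\subset N_n$. If $\sigma_n$ misses $N_n$, then so does $\Delta_n$. Otherwise $N_n\cap\Delta_n$ would contain a closed curve, and unique continuation would give $\Delta_n\subset N_n$. Thus the component of $\Si_n\cap\B(y_n,s/2)$ through $y_n$ is either contained in $\Delta_n$ or disjoint from it. In both cases $y$ is regular, in the second by (C2). Its leaf does not cross $S$, so near $y$ it lies in $\Pi$. Hence the points of the piece that lie over $\Pi$ form an open and closed subset of it.
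\end{proof}

We call the pieces lying over $\cP$ {\em thin}. Every other piece lies over a component $V$ of $\R^3-\cP$. We call $V$ a {\em slab}, although it may be a halfspace or all of $\R^3$.

\begin{lemma}\label{proper}
Points in different pieces cannot have the same position in a slab $V$. Consequently, if $K\subset V$ is compact and $y_n\in\Si_n\cap K$ is deep, then the component of $\Si_n\cap K$ through $y_n$ has bounded diameter. In particular, this component is deep and disjoint from $\partial\Si_n$.
\end{lemma}

\begin{proof}
Otherwise there is a contact surface $G$ in $V$. Its exit points are positions of neck points, so they lie in $\partial V$. Its exits are isolated by Lemma~\ref{two}, and so by Lemma~\ref{noexit} there are none. Then $G$ is a plane, which gives a sheet in $V$. This contradicts the definition of $V$. The second statement follows from Lemma~\ref{pigeon}.
\end{proof}

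\begin{definition}{\rm
A closed set $\cE\subset\partial V$ is {\em screened} by a countable family $\cD$ of compact graphs in $V$ if there is a closed discrete set $Z$ with the following property. Every point of $\cE-Z$ is the center of a disk in $\partial V$ that is a uniform limit of graphs in $\cD$.}
\end{definition}

\begin{lemma}\label{screen}
Let $V$ be a slab and $\cY=X^{-1}(V)$. Then $\cE=\ov{X(\cY)}\cap\partial V$ is screened by a family of graphs consisting of regular points of $\cY$.
\end{lemma}

\begin{proof}
Let $\Pi$ be a boundary plane of $V$, and suppose that $V$ lies above it. By Lemma~\ref{thin}, every point of $\ov\cY-\cY$ is a neck point. Let $Z_0\subset\Pi$ be the set of positions in $\Pi$ of such points.

We first show that $Z_0$ has at most four points in any disk of radius $1/10$. Suppose that $z_1,\ldots,z_5\in\ov\cY$ have distinct positions in such a disk, and choose sheets $S_i$ with $z_i\in\ov{S_i}$. Over a common large compact domain, their lifts are pairwise disjoint or equal graphs. Let $S_1$ be the highest. There are arbitrarily short paths through $z_j$ from $\cY$ to $S_j$. Their lifts start above the lift of $S_1$ and end on or below it. If $X(z_j)$ were not a puncture of $S_1$, they would meet the lift of $S_1$, and $z_j$ would be a regular point of $S_1$. So all five positions are punctures of $S_1$, which is impossible.

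Now let $y^k\in\cY$ and $X(y^k)\to p\in\Pi-Z_0$. For some $c>0$ and all large $k$ we have $B(y^k,c)\subset\cY$. If $I(y^k)$ is bounded away from zero, then the one-sided curvature estimate gives graphs through the $y^k$ that converge to a disk of $\Pi$ centered at $p$. If this is the case for all $p$ and all such sequences, we are done, with $Z=Z_0$.

Otherwise $I(y^k)\to0$ for one such sequence. The graphs $T^k$ of Corollary~\ref{approx} are connected and meet $\cY$, so they lie in $\cY$. Their limit plane contains $p$ and lies in $\ov V$, so it is $\Pi$. These graphs screen the whole of $\Pi$.
\end{proof}

The next lemma concerns only stable surfaces, and does not involve $\cM$.

\begin{lemma}\label{far}
Let $V$ be an open slab or halfspace, and let $\cE\subset\partial V$ be screened by $\cD$. Let $U\subset\R^3$ be open, let $K_0\subset V$ be compact, and let $\G_m\subset V$ be stable minimal surfaces such that:
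\begin{enumerate}
\item In $U$, the exit points of the $\G_m$ accumulate only on $K_0\cup\cE$.
\item Every compact part in $U$ of a graph in $\cD$ is a limit of graphs that $\G_m$ does not cross.
\end{enumerate}
Then there are no paths $\alpha_m\subset\G_m$ of bounded length, lying in a fixed compact subset of $U$, that start in $K_0$ and whose endpoints approach $\partial V$.
\end{lemma}

\begin{proof}
Suppose there are such paths. A subsequence converges to a Lipschitz path, which first meets $\partial V$ at a point $p\in U$. Take base points on $\alpha_m$ that converge to a point slightly before $p$. By (C3), the $\G_m$ subconverge, where $\delta$ remains positive, to a stable surface $G$. It lies in $\ov V$, and hence in $V$ by the maximum principle. The rest of the path, up to $p$, is a divergent path of finite length in $G$.

The exit points of $G$ near $p$ lie in $\cE$. A path converging to a point of $U\cap(\cE-Z)$ must pass from one side of some graph of $\cD$ to the other. By hypothesis~2, no path in $G$ does this. So the exit points near $p$ lie in the discrete set $Z$, and the exit at $p$ is isolated. This contradicts Lemma~\ref{noexit}.
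\end{proof}

We will apply these results as follows. Let $V$ be a slab, and let $U$ be an open ball or $\R^3$. Exhaust $V\cap U$ by smooth strictly convex bodies $K_m$, perturbed slightly for each $n$ so as to be transverse to $\Si_n$. Suppose we are given deep sets in $\Si_n$. Let $O_{m,n}$ be the union of the components of $\Si_n\cap K_m$ that meet these sets, or meet the lifts of the first $m$ graphs given by Lemma~\ref{screen}. We call $O_{m,n}$ the {\em obstacle}.

Fix $m$. By Lemma~\ref{proper}, for almost all $n$ the obstacle is a compact surface with boundary in $\partial K_m$, and it accumulates only on $X(\cY)$. So (C5) applies to it. Lemma~\ref{far}, applied along a diagonal sequence $n=n(m)$, gives:
\begin{enumerate}[(F)]
\item Fix $L>0$ and compact sets $K_0\subset V$ and $U'\subset U$. Then the following holds for all large $m$ and almost all $n$. Let $\G$ be a surface obtained from (C5) with $O=O_{m,n}$ and $\partial\G\subset K_0\cup\partial K_m$. Then no path in $\G\cap U'$ of length at most $L$ joins $K_0$ to $\partial K_m$.
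\end{enumerate}
When $V=\R^3$, property (F) is obvious.

\section{The proof of Theorem~\ref{local}.}\label{sec5}

For a planar domain $\Si$, let $\kappa(\Si)$ be the supremum, over all tripods and crossings, of the distance to $\partial\Si$ divided by the size. It is finite. Indeed, the size of a tripod is at least $\Lambda^2\ell$, and $\ell$ is bounded below unless the tripod is within distance $\ell$ of $\partial\Si$. The size of a crossing is bounded below because $\Si$ is compact and embedded.

Suppose that $\kappa(\Si_n)\to\infty$. Choose a configuration in $\Si_n$ whose ratio exceeds $\kappa(\Si_n)/2$, and rescale it to have size $r=4$. Let $2D_n$ be its distance to $\partial\Si_n$, so that $D_n>\kappa(\Si_n)$. Set $\Si_n^\circ=\{d(\cdot,\partial\Si_n)>D_n\}$. Then the pairs $(\Si_n,\Si_n^\circ)$ are good, and the chosen configurations are deep. Place them at the origin and let $\cM$ be the limit. We will find a contradiction for each type of configuration.

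\subsection{The configuration is not a crossing.}

Suppose it is a crossing $(\cB_n,\beta_n)$, written in the coordinates of Definition~\ref{config}. Let $U=\B(\Lambda r)$. Let $\cB_n'$ be the part of the band with $3r/4\leq\varrho\leq3r/2$ and $|\vartheta|\leq3\pi/2$. It converges to a compact subset of a leaf.

\begin{assertion}\label{nosep}
No graph of gradient at most $\tau$, over a plane domain containing the projection of $\B(2r)$, has both endpoints of $\beta_n$ strictly on one side and $\cB_n'$ weakly on the other.
\end{assertion}

\begin{proof}
Scale so that $r=1$. Write such a graph as $\{f=0\}$, where $|\nabla f-\nu|\leq\tau$ for a unit vector $\nu$, with $f>0$ at the endpoints and $f\leq0$ on $\cB_n'$. Let $\nu_h$ be the horizontal part of $\nu$. By symmetry we may assume that $\nu_3\geq0$. Evaluating $f$ on $\cB_n'$ in the direction of $\nu_h$ gives $f(0)+\frac32|\nu_h|\leq3\tau$. The lower endpoint $p$ of $\beta_n$ has $p_3\leq\tau$, and
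\[
0<f(p)\leq f(0)+|\nu_h|+\nu_3p_3+2\tau\leq-\tfrac12|\nu_h|+\nu_3p_3+5\tau .
\]
Thus $|\nu_h|\leq12\tau$ and $p_3\geq-6\tau$. So $p$ lies vertically below a point of $\cB_n'$, and $\partial f/\partial x_3>0$. This gives $f(p)<0$, a contradiction.
\end{proof}

{\bf First suppose that the limit of $\cB_n'$ lies over a slab $V$.} If no sequence of points of $\beta_n$ converges to a point of $V$, then a plane parallel to $\partial V$ separates $\beta_n$ from $\cB_n'$. This contradicts Assertion~\ref{nosep}. So there are points $y_n\in\beta_n$ converging to a point of $V$.

Form the obstacle $O_{m,n}$ from the deep sets $\cB_n'$ and $\beta_n$. Let $F$ be its component containing $\cB_n'$. By (B3), $F$ is disjoint from $\beta_n$. Apply (C5) on the side of $F$ in $K_m$ that contains $y_n$. The resulting surface $\G$ is disjoint from $\beta_n$ and does not cross $\cB_n'$. Since it is homologous to $F$, it separates $y_n$ from the other side of $F$.

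Consider a generic segment from a point just on that other side of $\cB_n'$ to $y_n$. It meets $\G$ an odd number of times, and it lies in a compact subset of $V$ independent of $m$. By (F), for large $m$ and almost all $n$, these intersection points are at intrinsic distance at least $\Lambda r/4$ from $\partial\G$. By (D), the components of $\G\cap\B(2\mu r)$ through them are graphs of gradient at most $\tau$. One of these graphs separates the ends of the segment. It has $\beta_n$ strictly on one side and $\cB_n'$ weakly on the other, contrary to Assertion~\ref{nosep}.

{\bf Now suppose that the limit of $\cB_n'$ lies in a thin piece $Y$, over a plane $\Pi$.} The plane $\Pi$ is nearly horizontal. Suppose that every path in the disk $\Pi\cap\B(2\mu r)$ starting at the band lifts to $Y$. Then $\cB_n'$ is part of a graph in $\Si_n$ over most of this disk. This graph separates the endpoints of $\beta_n$ in $\B(\mu r)$, contrary to (B3). Hence some path in $Y$, over this disk, leads from the band to a neck point $z$.

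Let $S$ be a sheet with $z\in\ov S$; its plane is $\Pi$. The lifts of $S$ over $\B(3\mu r)$ lie in the same component of $\Si_n\cap U$ as $\cB_n$. If an endpoint of $\beta_n$ has its limit position in $\Pi$, then its limit lies in the closure of a thin piece, by Proposition~\ref{sheets} and Lemma~\ref{thin}. In that case we prolong $\beta_n$ slightly, staying on the same side of the band. We can arrange that the endpoint converges to a regular point whose position is not a puncture of $S$.

Apply Lemma~\ref{plug} at each puncture of $S$ in $\ov\B(\mu r)$. It shows that the two endpoints of $\beta_n$ lie on the same side of the lift of $S$, say above it. The lower endpoint is then squeezed between this lift and the band. So it converges to a regular point of a thin piece $Y'$, and the points of $S,Y',Y$ over its position occur in this order.

Let $s>0$ be small. Continue these three points along a path in $Y$, over $\B(2\mu r)$, to within intrinsic distance $s$ of $z$. By Lemma~\ref{two}, this is possible after perturbing the path. By the same lemma, we can move a further distance at most $s$ to a position about which the disk of radius $s/100$ lifts to all three pieces. The order is preserved. The middle disk contains a band of size $s/1000$, whose lift lies in the component of $\Si_n\cap U$ containing $\beta_n$. The two outer disks are joined through $z$ by a path of length at most $10s$, which is approximated by paths in the component containing $\cB_n$. This gives a crossing of size $s/1000$ in $\Si_n^\circ$, a contradiction.

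\subsection{The configuration is not a tripod.}

Suppose it is a tripod with $o=0$ and level $\ell_n$. We omit the index $n$ from its points and paths. Let $\ell=\lim\ell_n$ and $\psi_n=\Lambda\sqrt{4\ell_n}$. By (A2), $\psi_n\leq4$, and therefore $\ell_n\leq\psi_n/\Lambda^2$. Set
\[
b_i=B(z_i,\psi_n/100),\qquad\B_i=\B(z_i,\psi_n/100).
\]
Throughout, $\{i,j,k\}=\{1,2,3\}$. The connected set $\alpha_j\cup\alpha_k\cup b_j\cup b_k$ misses $\B_i$. We will choose a simple closed curve $\g_i\subset b_i$, and we let $F_i$ be the side of $\g_i$ that does not contain this set. Then $F_1,F_2,F_3$ are pairwise disjoint, and $F_i\cap b_j=\emptyset$.

For a generic $R\in(1000,1001)$ and almost all $n$, we will construct closed curves $\sigma_i\subset\partial\B(R)$ and paths $\eta_i\subset\ov\B(R)$ with the following properties.
\begin{enumerate}[(G1)]
\item The $\sigma_i$ are pairwise disjoint, and after scaling each is $10^{-2}$-close in $C^1$ to a great circle. The path $\eta_i$ joins $z_i$ to $\sigma_i$ and meets $\partial\B(R)$ only at its endpoint.
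\item Let $\Theta_i$ be the closed curve formed by $\eta_j\cup\alpha_j\cup\alpha_k\cup\eta_k$ and an arc outside $\ov\B(R)$. Then the linking number of $\sigma_i$ and $\Theta_i$ is zero.
\end{enumerate}
These properties are contradictory. By (G1), the three curves are graphs over one great circle, so some $\sigma_i$ separates the other two in the sphere. For that index the linking number is one.

Say that $i$ is of {\em neck type} if some neck point of $\cM$ is at distance at most $2\ell$ from the limit of $z_i$. Otherwise say that $i$ is of {\em slab type}. If $\ell=0$, then all three indices are of neck type.

{\bf Construction for an index of neck type.} If $\ell=0$, apply Proposition~\ref{sheets} with $x_n=z_i$ and $\ve_n=\psi_n/200$. This is allowed because $\psi_n/\ell_n\to\infty$. If $\ell>0$, apply it to a neck point within distance $2\ell$ of $z_i$. In both cases the body of the core lies in $b_i$.

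Let $\g_i$ be the curve of the core. Let $S_i\subset\cM$ be the sheet given by the proposition on the side $F_i$. Choose $R$ so that $\partial\B(R)$ avoids its punctures, and let $\sigma_i$ be the intersection of its lift with $\partial\B(R)$.

If $\ell=0$, let $\eta_i$ run in $b_i$ to the first ring, then along the successive rings and their connecting paths, and finally along the lift of $S_i$. If $\ell>0$, let $\eta_i$ run in $b_i$ to the lift of $S_i$, and continue in this lift while avoiding $\B_j\cup\B_k$. In both cases $\eta_i\subset b_i\cup F_i$.

{\bf Construction for the indices of slab type.} Here $\ell>0$, so by (A1) the limit of the tripod lies in one piece. This piece is not thin. Indeed, a point of a thin piece with no neck point within distance $2\ell$ has $I\geq\rho\geq2\ell$. So the piece lies over a slab $V$. Let $\g_i$ be a smoothing of the simple geodesic loop of length $2\ell_n$ at $z_i$. These loops and the tripod stay in a compact subset of $V$.

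Take $U=\R^3$, and form the obstacle from the deep sets $\alpha_i\cup b_i$, $i=1,2,3$. For large $m$, the tripod and the loops lie in one component $O'$ of the obstacle. Since $\Si_n$ has genus zero and $\g_i$ is noncontractible, $\g_i$ does not bound in $O'$. By the Mayer-Vietoris sequence, it does not bound mod~2 in at least one of the two sides of $O'$ in $K_m$. Apply (C5) to $F_i\cap O'$ on such a side. Do this successively for all indices of slab type, and let $\G_i$ be the component containing $\g_i$ of the surface obtained.

The $\G_i$ are pairwise disjoint, and $\G_i$ meets the obstacle only in $F_i$. Each $\G_i$ has further boundary on $\partial K_m$, since $\g_i$ does not bound. By (F), we can fix $m$ so that this further boundary is at intrinsic distance at least $2\Lambda_0R$ from $\g_i$, for almost all $n$.

Lemma~\ref{annulus} gives an annulus $\cA_i\subset\G_i$, which runs from inside $\B_i$ out to radius $2R$. Let $\sigma_i=\cA_i\cap\partial\B(R)$. Let $\eta_i$ run in $\G_i\cap\B_i$ to $\cA_i$, and then in $\cA_i$ to $\sigma_i$. We can make it avoid $\B_j$ and $\B_k$. Indeed, the radius of $\B_j$ is at most $|z_i-z_j|/100$, and $\cA_i$ is nearly flat on the scale $|z_i-z_j|$; the same holds for $\B_k$.

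The body $K_m$ is at positive distance from $\cP$. Hence the surfaces $\G_i$ stay away from the sheets $S_j$, and (G1) holds. It remains to check (G2).

{\bf Proof of (G2) for an index $i$ of slab type.} The curve $\sigma_i$ bounds the union of $\cA_i\cap\ov\B(R)$ with a disk in $\B_i$. By construction, $\Theta_i$ misses $\B_i$. It also misses $\G_i$. Indeed, each point of $\Theta_i\cap K_m$ lies either in another surface $\G_j$ or $\G_k$, or in the obstacle outside $F_i$. So the linking number is zero.

{\bf Proof of (G2) for an index $i$ of neck type.} Inside $\ov\B(R)$, the curve $\Theta_i$ consists of deep points of $\Si_n-(F_i\cup b_i)$ and possibly of arcs in $K_m$. The latter stay away from the plane of $S_i$. Write $\sigma^0,\sigma^1,\ldots$ for the rings in $F_i$ given by Proposition~\ref{sheets}, with radii $t_0,t_1,\ldots$

Rescale by $1/t_0$. Then $\sigma^0$ converges to a curve that bounds a disk with finitely many punctures in a sheet. The lifts of this punctured disk lie in the body of the core. The body is a component of the intersection of $\Si_n$ with a larger ball, and it misses $\Theta_i$. By Lemma~\ref{plug}, small circles about the punctures do not link $\Theta_i$. Hence $\sigma^0$ does not link $\Theta_i$.

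Next suppose that, for almost all $n$, two consecutive rings $\sigma^h,\sigma^{h+1}$ have different linking numbers with $\Theta_i$, where $h=h(n)$. Rescale by $1/t_h$. By item~2 of Proposition~\ref{sheets}, the limit rings bound an annulus with finitely many punctures in a sheet. Its lifts lie in $F_i$, so they miss $\Theta_i$. A small ball about any of these punctures misses $\g_i$. In such a ball, $F_i$ and $\Theta_i$ therefore lie in different components of the surface. By Lemma~\ref{plug}, small circles about the punctures do not link $\Theta_i$. So the two linking numbers agree, a contradiction.

The same argument in $S_i$ compares the last ring with $\sigma_i$. This proves (G2) and completes the proof of Theorem~\ref{local}.\hfill$\Box$

\section{The proof of Theorem~\ref{main}.}\label{sec6}

Outside a compact subdomain, $M$ consists of finitely many surfaces of genus zero. So we may assume that $M$ has genus zero and nonempty compact boundary. By (C6), it suffices to show that $M$ has countably many ends.

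Exhaust $M$ by planar domains $\Si_n\supset\partial M$, and let $\Si_n^\circ=\{d(\cdot,\partial\Si_n)>C\}$. By Theorem~\ref{local}, these pairs are good. Let $\cM$ be their limit, and define $\cP$ as in Section~\ref{sec4}. Deep sequences diverge in $M$. Conversely, any divergent sequence becomes deep if we run through it slowly enough.

Let $p\in\R^3$ be a {\em limit point} of $M$, that is, the limit of a sequence that diverges in $M$. Such a sequence gives two points of $\cM$ with position $p$ at infinite distance. By Lemmas~\ref{thin} and~\ref{proper}, $p\in\cP$. So if $\cP=\emptyset$, then $M$ is proper and we are done.

Assume that $\cP\neq\emptyset$. Away from a discrete set, each plane of $\cP$ is a smooth limit of graphs that diverge in $M$. Suppose that a small interior disk of $M$ met such a plane. It would either cross the plane or lie in it, and in the second case so would all of $M$. Either way the disk would meet these graphs, contrary to embeddedness. So, after removing a collar of $\partial M$, we may assume that $M$ lies in one component $V$ of $\R^3-\cP$. Then $M$ is proper in $V$, and $\partial V$ is screened by graphs contained in $M$.

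\begin{assertion}\label{oneend}
Let $E_1,E_2\subset M$ be disjoint end representatives, and let $\Pi$ be a boundary plane of $V$. Then $E_1$ and $E_2$ cannot both have limit points in $\Pi$.
\end{assertion}

\begin{proof}
Suppose they do, and normalize so that $\Pi=\{x_3=0\}$ and $V$ lies above it. A limit point of $E_i$ in $\Pi$ gives a point of $\cM$ over $\Pi$. This point is a neck point or lies in a thin piece. A thin piece is either a whole plane or has a neck point in its closure. By Proposition~\ref{sheets}, the galaxy of the point therefore contains a sheet over $\Pi$, and the lifts of this sheet lie in $E_i$. Hence there is a vertical line that meets both $E_1$ and $E_2$ transversely at arbitrarily small heights.

Choose a smooth convex body $K_0\subset V$ whose interior contains $\partial M\cup\partial E_1\cup\partial E_2$. Exhaust $V$ by smooth strictly convex bodies $K_m$. We take all these bodies transverse to $M$. Let $W$ be the closure of a component of $K_m-(K_0\cup M)$. Minimize area in $W$ among mod~2 chains homologous to $E_1\cap\partial W$ and with the same boundary. Let $\G_m$ be the union over all $W$ of the parts of these minimizers outside $K_0$. As in (C5), $\G_m$ is a stable minimal surface that does not cross $M$. Its exit points lie in $\partial K_0\cup\partial K_m$. By its homology class, it meets every path in $K_m-K_0$ from $E_1$ to $E_2$.

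Fix $h>0$ smaller than the height of every point of $K_0$. Choose a segment of the vertical line, below height $h$, that joins $E_1$ to $E_2$. For large $m$, it contains a point $y_m\in\G_m$. By Lemma~\ref{far}, the intrinsic distance in $\G_m$ from $y_m$ to $\partial K_m$ tends to infinity.

Let $d_m$ be the intrinsic distance in $\G_m$ from $y_m$ to $K_0$. If $d_m\to\infty$ along a subsequence, then the $\G_m$ have a complete stable limit. This limit is a horizontal plane at a height in $(0,h]$. But $M$ has points on both sides of that plane, so it crosses $\G_m$ for large $m$. This contradiction shows that $d_m$ is bounded, and we may assume that $d_m\to d(h)<\infty$.

Now let $h\to0$, and choose $m=m(h)$ large. If $d(h)\to\infty$ along a sequence, then Lemma~\ref{blow} applies to $\G_m/d_m$ and gives $|y_m|/d_m\to1$. This is impossible, because the points $y_m$ are bounded. So $d(h)$ remains bounded. We then have paths of bounded length in $\G_m$, starting in a fixed compact subset of $V$, whose endpoints approach $\Pi$. This contradicts Lemma~\ref{far}.
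\end{proof}

Suppose that an end of $M$ has no representative that is proper in $\R^3$. Then all its representatives have limit points in $\partial V$. There are at most two boundary planes, and the representatives form a directed family. So one plane contains limit points of all of them. By Assertion~\ref{oneend}, $M$ has at most two such ends.

Every other end has a proper representative, and by (C6) this representative has countably many ends. These representatives define an open cover of the remaining ends. The space of ends is second countable, so the cover has a countable subcover. Therefore $M$ has countably many ends, and (C6) shows that $M$ is proper.\hfill$\Box$

\section{The proof of Corollary~\ref{cor}.}

An end of finite genus has a representative with finite genus and compact boundary. This representative is proper by Theorem~\ref{main}. Being noncompact, it is unbounded, which proves item~1. Item~2 follows from Theorem~\ref{main}, (C6) and the Halfspace Theorem~\cite{hm}. Item~3 follows from Theorem~\ref{main} and the classification of properly embedded minimal surfaces of genus zero, due to L\'opez and Ros~\cite{lr}, Collin~\cite{co}, Meeks and Rosenberg~\cite{mr05}, and Meeks, P\'erez and Ros~\cite{mpr15}.\hfill$\Box$

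\end{document}
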